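\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\yY}{\mathcal Y}
\newcommand{\dD}{\mathcal D}
\newcommand{\eE}{\mathcal E}
\newcommand{\oA}{\overline A}
\newcommand{\oM}{\overline M}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Bs}{Bs}

\title[Uniform Algebraic Hyperbolicity of Complements]{Uniform Algebraic Hyperbolicity of Complements of Very General Hypersurfaces}
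\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the best constant in the algebraic Green-Griffiths-Lang inequality for the complement of a very general hypersurface of degree $d$ in $\PP^n$, for curves of arbitrary genus. This constant is at most $d-n-1$. We show that it is at least $\frac13(d-n-1)-O(1)$ in every dimension, and that it equals $d-n-1-O(1)$ when $d-n\le\sqrt d$. In degree $2n$ we raise the constant $1$ of Chen, Riedl and Yeong to $\frac25(n-1)$. The exceptional loci are explicit.
\end{abstract}

\maketitle

\section{Introduction}

The canonical class of a log variety is expected to control the topology of the algebraic curves on it. The usual qualitative form of this expectation is the algebraic Green-Griffiths-Lang Conjecture. Throughout, we work over $\CC$, and a \emph{curve} on a variety is a map $f$ from a smooth projective curve $C$ that is birational onto its image.

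\begin{Conjecture}\label{conj}
Let $(X,D)$ be a log smooth projective pair with $K_X+D$ big, and let $L$ be ample. For some $\epsilon>0$ and some closed $S\subsetneq X$, all curves with $f(C)\not\subset D\cup S$ satisfy
\[2g(C)-2+|f^{-1}(D)|\ge\epsilon\deg f^*L.\]
\end{Conjecture}

Let $D\subset\PP^n$ be a very general hypersurface of degree $d$, and let $L=\OO_{\PP^n}(1)$. Chen, Riedl and Yeong \cite[Theorem 1.3]{CRY} prove the conjecture for $d=2n$, with $\epsilon=1$ for $n\ge3$ and $\epsilon=\frac12$ for $n=2$. They ask whether a larger $S$ allows a better constant. No choice of $S$ allows $\epsilon>d-n-1$ (Proposition \ref{prop-sharp}), so for $d=2n$ the known bounds differ by a factor that grows linearly with $n$. We reduce this factor to an absolute constant.

\begin{Theorem}\label{thm-main}
Let $D\subset\PP^n$ be a very general hypersurface of degree $d\ge n+2$, where $n\ge2$. There is a closed subset $S\subsetneq\PP^n$ such that every curve $f:C\to\PP^n$ with $f(C)\not\subset D\cup S$ satisfies
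\begin{equation}\label{eqn-main}
2g(C)-2+|f^{-1}(D)|\ge\left(\frac{d-n-1}{3-2\left(\frac{n+1}{d}\right)^2}-200\right)\deg f^*L.
\end{equation}
If $d=2n$ and $n\ge3$, then it also satisfies
\begin{equation}\label{eqn-2n}
2g(C)-2+|f^{-1}(D)|\ge\tfrac25(n-1)\deg f^*L.
\end{equation}
One can take for $S$ the closure of the union of the curves of degree at most $n$, not contained in $D$, for which $2g(C)-2+|f^{-1}(D)|<\deg f^*(K_{\PP^n}+D)$. For \eqref{eqn-2n}, the lines meeting $D$ in at most $n$ points suffice.
\end{Theorem}

Inequality \eqref{eqn-2n} improves on \cite{CRY} for all $n\ge4$ and is optimal up to the factor $\frac52$. The denominator in \eqref{eqn-main} is less than $3$ and tends to $1$ as $d/n\to1$. Thus \eqref{eqn-main} is asymptotically optimal when $d-n\to\infty$ and $d/n\to1$. For $d-n\le\sqrt d$ its coefficient is within $204$ of the upper bound $d-n-1$.

It is observed in \cite{CRY} that the constant $1$ is not quite enough to treat the cyclic cover of degree $2n$ branched along $D$. The new constant is enough.

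\begin{Corollary}\label{cor-cyclic}
Let $n\ge4$. On the cyclic cover of $\PP^n$ of degree $2n$ branched along a very general hypersurface of degree $2n$, every curve outside a proper closed subset satisfies $2g-2\ge\frac15(2n-7)\deg$, where the degree is taken with respect to the pullback of $L$.
\end{Corollary}

The natural optimal statement is that every $\epsilon<d-n-1$ is admissible. We neither prove nor disprove it. Moreover, \eqref{eqn-main} gives no positive constant when $d-n\le200$, and we do not improve \cite{CRY} for $n=2,3$.

The variational method for curves on very general hypersurfaces goes back to Clemens \cite{Cle}, Ein \cite{Ein} and Voisin \cite{Voi}, and was developed further in \cite{ClR,CoR}. For complements, Chen \cite{Che} and Pacienza and Rousseau \cite{PR} obtain $\epsilon=d-2n$ with $S$ empty, which remains better than \eqref{eqn-main} for $d\ge3n$. Abe \cite{Abe}, working over a base curve, obtains the coefficient $1$ for $d>\frac{3n+3}2$ outside the lines meeting $D$ in at most two points. For $d\le2n$ we know of no earlier coefficient larger than $1$ that is valid for all curves outside a proper closed subset.

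Vojta's conjecture \cite{Voj} predicts the sharp coefficient for curves of bounded gonality. It is a theorem of Yamanoi \cite{Yam} for families of curves, and Liu, Zhang and Zhang \cite{LZZ} give a new proof of that case. Recent work in higher dimension concerns curves of genus at most one on surfaces \cite{SMT} and, as reported in \cite{LZZ}, points of bounded degree \cite{Pen}. Unrestricted curves behave differently. The Shimura varieties studied in \cite{ACG} carry Zariski dense sets of curves whose canonical degree is $\dim X$ times $2g-2$. A comparison independent of the dimension, as in Theorem \ref{thm-main}, therefore fails for general pairs.

In Section \ref{sec-var} we show that a curve violating Theorem \ref{thm-main} is a section of a slowly moving family of rational normal curves. These play the role of the associated lines of \cite{Voi,ClR,CRY}. The idea of finding them from the instability of a Lazarsfeld bundle is taken from \cite{CRY}. In Section \ref{sec-ruled} we bound the Euler characteristic of such a section by applying the Milnor-Wood argument to a braid monodromy. This is modelled on Bogomolov's proof of the Szpiro inequality \cite{ABKP,BKP}. It replaces Yamanoi's theorem, whose error term is not explicit enough for our purpose.

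\section{Notation and conventions}

\subsection{Numerical invariants}
For a curve $f:C\to\PP^n$ not contained in $D$, put $e=\deg f^*L$ and
\[k=d-n-1,\qquad \chi=\frac{2g(C)-2+|f^{-1}(D)|}{e},\qquad\kappa=k-\chi.\]
Note that $\chi\ge-1$. We also put
\[u=\frac kd,\qquad\Phi=\frac{k}{1+4u-2u^2},\]
so that \eqref{eqn-main} reads $\chi\ge\Phi-200$. Since $0<u<1$, one checks that
\begin{equation}\label{eqn-Phi}
\frac k3\le\Phi\le\frac d3,\qquad k-\Phi\ge\frac{2uk}3,\qquad(1-u)\Phi\le\frac d8.
\end{equation}

The general member of a family of curves that dominates $\PP^n$, with constant genus and constant $|f^{-1}(D)|$, has $\chi\ge k$ \cite[Proposition 2.1]{CRY}. Curves of degree at most $n$ fall into finitely many families on which these two numbers are constant. Hence the set $S$ described in Theorem \ref{thm-main} is a proper subset.

\subsection{Slopes and Lazarsfeld bundles}
For a coherent sheaf $V$ on $C$ we write $\dg V=(\deg V)/e$. The \emph{slopes} $\mu_i$ of a bundle $V$ are its Harder-Narasimhan slopes, computed with $\dg$ and repeated according to rank. In characteristic zero, the slopes of a tensor product are the sums of the slopes of the factors, and semistability is preserved by finite pullback. We use two elementary bounds.
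\begin{itemize}
\item[(S1)] A subsheaf $G$ of a trivial bundle has all its slopes in $[\dg G,0]$.
\item[(S2)] If $\pi:C'\to C$ is finite of degree $a$, with $C'$ integral, and $\mathcal L$ is a line bundle on $C'$, then the slopes of $\pi_*\mathcal L$ are at most $\deg\mathcal L/(ae)$.
\end{itemize}
For (S2), note that a semistable subbundle of $\pi_*\mathcal L$ maps nontrivially to $\mathcal L$ after pullback to the normalization of $C'$.

For $\delta\ge0$, let $V^\delta\subset V$ be the largest subbundle with all slopes at least $-\delta$. Every map from a bundle with slopes at least $-\delta$ to $V$ lands in $V^\delta$. The \emph{excess} of $V$ is
\[\ex_\delta V=\max_Q\,(-\dg Q-\delta\rk Q)=\sum_i(-\mu_i-\delta)^+,\]
where $Q$ runs over the quotients of $V$. The maximum is attained at $V/V^\delta$. An exact sequence $0\to V'\to V\to V''\to0$ gives
\begin{equation}\label{eqn-ex}
\ex_\delta V'-\dg V''-\delta\rk V''\le\ex_\delta V\le\ex_\delta V'+\ex_\delta V''.
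\end{equation}

Let $A_j=H^0(\OO_{\PP^n}(j))$. We write $M_j$ for the kernel of $A_j\otimes\OO_C\to f^*L^j$, the pullback of the Lazarsfeld bundle. The slopes of $M_1$ are denoted by $-\lambda_i$, where
\[\lambda_1\ge\dots\ge\lambda_n\ge0,\qquad\lambda_1+\dots+\lambda_n=1.\]

\subsection{Associated curves}
Let $\KK=\CC(C)$, and let $p\in\PP^n(\KK)$ be the point defined by $f$. An \emph{associated curve} is an integral curve $Z\subset\PP^n_\KK$ through $p$. Its closure $Y\subset C\times\PP^n$ is a surface containing the graph $\sigma$ of $f$. We write $\pi$ for projections to $C$ and $H$ for pullbacks of $L$. The \emph{height} of $Z$ is $\eta=(H^2\cdot Y)/e$.

\section{A variational argument}\label{sec-var}

In this section $D$ is very general and $f(C)\not\subset D$. Our aim is the following.

\begin{Theorem}\label{thm-assoc}\leavevmode
\begin{enumerate}
\item If $e>n$ and $\chi<\Phi-200$, then there is an associated rational normal curve whose height satisfies $\frac12d^2\eta\le\Phi+10/u$.
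\item If $d=2n$, $n\ge3$ and $\chi<\frac{n-1}2$, then there is an associated line of height $\eta<\frac1{2n}$. If this line meets $D$ in at least three geometric points, then $\chi\ge1+(2n^2-6n+2)\eta$.
\end{enumerate}
\end{Theorem}

Here a rational normal curve may have any degree $a\le n$.

\subsection{Setup}
Pairs consisting of a form $F\in A_d$ and an integral curve not contained in $V(F)$ are parametrized by countably many varieties with an action of $GL(n+1)$. By Noetherian induction, we can divide them into countably many smooth invariant strata $B$ with the following properties.
\begin{itemize}
\item The normalizations of the curves form a smooth equivariant family $\yY\to B$.
\item The reduced preimage $\dD\subset\yY$ of the universal hypersurface is \'etale over $B$.
\item The Harder-Narasimhan filtrations of $M_1$ on the fibers come from a filtration by subbundles on $\yY$, which is equivariant by uniqueness.
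\item The map $B\to A_d$ is either smooth or not dominant.
\end{itemize}
Since $D=V(F)$ is very general, $C$ is the fiber over a point $b$ of a stratum that is smooth over $A_d$.

Put $\mathcal T=T_\yY(-\log\dD)|_C$, so that $\dg\mathcal T=-\chi$. The action gives logarithmic vector fields on $\yY$. Hence $\mathcal T$ surjects onto the pullback of the tangent bundle of any homogeneous space to which $\yY$ maps equivariantly. Let $T$ be the kernel of $\mathcal T\to f^*T_{\PP^n}$.

\begin{Proposition}\label{prop-setup}
For some $c\ge0$ there is an exact sequence
\[0\to T\to M_d\oplus\OO_C^{c}\to N\to0,\qquad\rk N=n-1,\quad\dg N=-\kappa.\]
Choose some of the steps of the Harder-Narasimhan filtration of $M_1$, and let $\mathfrak q\subset\End M_1$ be the subbundle preserving them. Then $T$ surjects onto $(\End M_1)/\mathfrak q$.
\end{Proposition}

\begin{proof}
Let $v$ be a local section of $T$, with images $\dot b\in T_bB\otimes\OO_C$ and $\dot F\in A_d\otimes\OO_C$. Since $v$ fixes the point of $\PP^n$ and is logarithmic, $\dot F(p)=\alpha F(p)$ for a regular function $\alpha$. The map $v\mapsto(\dot b,\alpha)$ is injective because $f$ is not constant. The linear map $T_bB\oplus\CC\to A_d$ given by $\dot F-\alpha F$ is surjective, so the kernel of $(T_bB\oplus\CC)\otimes\OO_C\to f^*L^d$ has the form $M_d\oplus\OO_C^c$. This kernel has rank $\dim B$ and $\dg=-d$. It contains $T$, which has rank $\dim B+1-n$ and $\dg T=-\chi-(n+1)$. This proves the first claim.

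The chosen steps, together with $M_1$, define an equivariant map from $\yY$ to a variety $\Fl$ of flags in $A_1$. So $T$ surjects onto the pullback of $T_{\Fl/\PP^n}$, which is $(\End M_1)/\mathfrak q$.
\end{proof}

\subsection{Lazarsfeld bundles and hyperplane sections}
Fix a general linear form $x$. Let $P\subset C$ be the set of its $e$ zeros, and put
\[\oA_j=A_j/xA_{j-1},\qquad\oM_j=\ker\left(\oA_j\otimes\OO_C\to f^*L^j|_P\right)\qquad(1\le j\le d).\]
Then $\dg\oM_j=-1$, and the Snake Lemma gives exact sequences
\begin{equation}\label{eqn-filt}
0\to M_{j-1}\xrightarrow{\ x\ }M_j\to\oM_j\to0.
\end{equation}
In particular $\oM_1\cong M_1$. Write $E_j=E_j(\delta)=\ex_\delta\oM_j$.

\begin{Proposition}\label{prop-basic}
For all $\delta\ge0$ we have $1\ge E_1\ge E_2\ge\dots\ge E_d$ and
\begin{equation}\label{eqn-basic}
\kappa+\sum_{i,l}(\lambda_i-\lambda_l-\delta)^+\le(n-1)\delta+\sum_{j=1}^dE_j(\delta).
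\end{equation}
In particular $\kappa\le(n-1)\lambda_1\le n-1$.
\end{Proposition}

\begin{proof}
Multiplication by a linear form with no zeros on $P$ embeds $\oM_j$ in $\oM_{j+1}$, and the cokernel is a trivial bundle. So $E_{j+1}\le E_j$ by \eqref{eqn-ex}. By \eqref{eqn-filt}, $\ex_\delta M_d\le\sum E_j$. By Proposition \ref{prop-setup} and \eqref{eqn-ex}, $\ex_\delta M_d\ge\ex_\delta T+\kappa-(n-1)\delta$. For the full filtration, the slopes of $(\End M_1)/\mathfrak q$ are the negative numbers among the $\lambda_l-\lambda_i$. Hence $\ex_\delta T$ is at least the double sum in \eqref{eqn-basic}. For the last claim, take $\delta=\lambda_1$.
\end{proof}

For a given $\delta>0$, put $I_j=\oM_j^{\,\delta}$, $Q_j=\oM_j/I_j$ and $s_j=\rk Q_j$. We have $\oA_1I_j\subset I_{j+1}$. Let $\widetilde I_j$ be the saturation of $I_j$ in $\oA_j\otimes\OO_C$.

\begin{Lemma}\label{lem-point}
If $E_j>0$, then $0<s_j<1/\delta$, and for some $t\in P$ all forms in the fiber of $\widetilde I_j$ at $t$ vanish at $f(t)$.
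\end{Lemma}

\begin{proof}
Since $\dg I_j\le0$, we have $\delta s_j<-\dg Q_j\le1$. If there were no such $t$, then $\widetilde I_j+\oM_j=\oA_j\otimes\OO_C$. This would make $Q_j$ a quotient of a trivial bundle, although $\dg Q_j<0$.
\end{proof}

\begin{Lemma}\label{lem-decay}
Let $r$ be the number of $\lambda_i$ exceeding $\delta$, and let $\gamma=\sum_{i>r}\lambda_i$. If $E_j>0$, then $(j-1)\gamma\le(r+1)\lambda_1$.
\end{Lemma}

\begin{proof}
The bundle $(A_1\otimes\OO_C)/M_1^\delta$ has rank $r+1$ and $\dg=\gamma$. The first step $W$ of its Harder-Narasimhan filtration has slope $\mu\ge\gamma/(r+1)\ge0$. So $W$ is not contained in $M_1/M_1^\delta$, and the evaluation $W\to f^*L$ is nonzero. As $x$ is general, it is nonzero at each point of $P$.

The map $M_1^\delta\otimes A_{j-1}\to Q_j$ vanishes, so multiplication induces a map $M_1\otimes W^{\otimes(j-1)}\to Q_j$. Suppose that this map is zero. For $t\in P$, lift a local section of $W$ to a section $\alpha$ of $A_1\otimes\OO_C$ whose value at $t$ does not vanish at $f(t)$. Since $M_1\to\oA_1\otimes\OO_C$ is generically an isomorphism, $\alpha^j$ is a section of $\widetilde I_j$. This contradicts Lemma \ref{lem-point}. The map is therefore nonzero, and so $-\lambda_1+(j-1)\mu<-\delta$.
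\end{proof}

We can now show that when $\kappa$ is large, the excess persists to high degree.

\begin{Proposition}\label{prop-persist}
If $\kappa>200$, then $E_{\lceil n/2\rceil}(\frac{\kappa}{2n})>0$.
\end{Proposition}

\begin{proof}
Note that $n>200$. For $i\ge0$ put $\delta_i=(\frac\kappa2+i)/n$ and $\epsilon_i=E_1(\delta_i)$, and let $l_i$ be the number of $j$ with $E_j(\delta_i)>0$. The $\lambda_l$ have mean $1/n$, so by convexity the double sum in \eqref{eqn-basic} is at least $nE_1(\delta+\frac1n)$. Thus
\begin{equation}\label{eqn-rec}
l_i\epsilon_i\ge n\epsilon_{i+1}+\tfrac\kappa2-i.
\end{equation}
Suppose that the proposition fails, so that $l_i<n/2$ for all $i$. Induction on \eqref{eqn-rec} gives $\epsilon_i\le2^{-i}$ for $i\le\kappa/2$, and $\epsilon_i\le2^{-i}+2i/n$ for all $i$. Since $\lambda_1\le\delta_i+\epsilon_i$, the choice $i=\lceil\log_2n\rceil$ gives $n\lambda_1\le\kappa+3\log_2n$.

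Now take $i=\lfloor\kappa/4\rfloor\ge50$, and let $r$ and $\gamma$ be as in Lemma \ref{lem-decay} for $\delta=\delta_i$. By \eqref{eqn-rec}, $r\ge1$. We also have $r\le n\epsilon_{i-1}\le2^{1-i}n$, so
\[\gamma=1-\epsilon_i-r\delta_i\ge1-2^{-i}-2^{1-i}\kappa\ge\tfrac12.\]
Lemma \ref{lem-decay} yields
\[l_i\le1+4r\lambda_1\le1+2^{3-i}(\kappa+3\log_2n)\le2+\log_2n.\]
Applying \eqref{eqn-rec} to $i$ and to $i+1$ gives $n\epsilon_{i+1}\le l_i$ and $l_{i+1}\epsilon_{i+1}\ge1$. As $l_{i+1}\le l_i$, we get $n\le(2+\log_2n)^2$, which is false for $n>200$.
\end{proof}

\subsection{Stability and associated curves}
Let $\Bs(M_j^\delta)\subset\PP^n_\KK$ be the common zero locus of the generic fiber of $M_j^\delta$. There are finitely many of these loci for $j\le d$, and they do not depend on $x$. We may therefore assume that $x$ is general with respect to all of them.

\begin{Lemma}\label{lem-det}
Let $\Gamma\subset V(x)_\KK$ be a finite scheme, and let $C'$ be an irreducible component of its closure in $C\times\PP^n$. Let $V$ and $V'$ be bundles on $C$ with generic fibers $H^0(\OO_\Gamma(j))$ and $H^0(\OO_\Gamma(j+1))$, such that $\oA_1V\subset V'$. Then $H\cdot C'\le\deg V'-\deg V$.
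\end{Lemma}

\begin{proof}
The determinant of $y:V\to V'$ is a polynomial in $y\in\oA_1$ whose coefficients are sections of $\det V'\otimes\det V^{-1}$. Its height, as a point of a projective space over $\KK$, is thus at most $\deg V'-\deg V$. Up to a nonzero scalar it equals $\prod y(z)$, where $z$ runs over the geometric points of $\Gamma$ with multiplicity. By Gauss's lemma its height is the sum of the heights of these points, which is at least $H\cdot C'$.
\end{proof}

We use the following case of the theorems of Macaulay and Gotzmann \cite[\S\S4.2--4.3]{BH}. If a space of forms of degree $j$ has codimension $s\le j$, then the ideal it generates has codimension at most $s$ in degree $j+1$. If equality holds, then the ideal has codimension $s$ in all higher degrees.

\begin{Proposition}\label{prop-curve}
Suppose that $e>n$ and that $E_l(\delta)>0$ for an integer $l$ with $8/\delta\le l\le n$. Then there is an associated curve of degree less than $1/\delta$ and height $0<\eta\le2/l$. Its closure $Y$ meets $V(x)$ in an integral curve.
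\end{Proposition}

\begin{proof}
By Lemma \ref{lem-point} and Macaulay's theorem, $s_j$ is non-increasing for $2/\delta\le j\le l$, and it drops at most $1/\delta-1$ times. So at least $l-3/\delta\ge l/2$ integers $j\in[2/\delta,l-1]$ have $s_j=s_{j+1}$. For one of them,
\[\dg Q_{j+1}-\dg Q_j=E_j-E_{j+1}\le2/l.\]
By Gotzmann's theorem, the generic fiber of $I_j$ cuts out a scheme $\Gamma\subset V(x)_\KK$ of length $s_j\le j$. A scheme of length at most $j+1$ imposes independent conditions on forms of degree $j$. It follows that $Q_j$ and $Q_{j+1}$ have generic fibers $H^0(\OO_\Gamma(j))$ and $H^0(\OO_\Gamma(j+1))$. It also follows that the fiber of $\widetilde I_j$ at any $t\in C$ consists of all forms vanishing on the flat limit $\Gamma_t$, and that these forms have no other common zero. By Lemmas \ref{lem-point} and \ref{lem-det}, the closure of $\Gamma$ has a component $C'$ that contains $(t,f(t))$ for some $t\in P$, and $H\cdot C'\le2e/l$.

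The generic fiber of $M_j^\delta$ has codimension at most $j/\delta+1<\binom{j+2}2$ in $A_j\otimes\KK$. A surface imposes at least $\binom{j+2}2$ conditions on forms of degree $j$. So does an integral curve of degree greater than $j$, since its hyperplane section imposes at least $i+1$ conditions in each degree $i\le j$. Hence $\Bs(M_j^\delta)$ has dimension at most one and does not contain the constant curve $f(C)_\KK$.

Since $M_j^\delta$ maps into $I_j$, we have $\Gamma\subset\Bs(M_j^\delta)$. As $x$ is general, $C'$ lies in the closure $Y$ of a one-dimensional component $Z$ of $\Bs(M_j^\delta)$. The surface $Y$ meets $\sigma$ over a point of $P$, so it contains $\sigma$, again because $x$ is general. Since $Z\ne f(C)_\KK$, the image of $Y$ in $\PP^n$ is a surface. Thus $\eta>0$, and by Bertini's theorem $Y\cap V(x)$ is integral, hence equal to $C'$. This gives $\deg Z\le s_j$ and $\eta e=H\cdot C'\le2e/l$.
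\end{proof}

For the rest of this subsection, assume that $e>n$ and $\chi<\Phi-200$. Then $200<\kappa<n$. Propositions \ref{prop-persist} and \ref{prop-curve} give an associated curve $Z$ whose degree $a$ and height $\eta$ satisfy
\begin{equation}\label{eqn-first}
a<\frac{2n}\kappa<\frac n{100},\qquad0<\eta\le\frac4n,\qquad a\eta<\frac1{25}.
\end{equation}
Let $C'=Y\cap V(x)$, and put
\[J_j=\ker\left(\oA_j\otimes\OO_C\to\pi_*\OO_{C'}(j)\right),\qquad h_j=-\dg J_j.\]
By (S2), $h_j\le j\eta$. Since $C'$ contains $(t,f(t))$ for all $t\in P$, we have $J_j\subset\oM_j$.

\begin{Proposition}\label{prop-rnc}
The $a$ geometric points of $Z\cap V(x)$ are linearly independent, and $Z$ is a rational normal curve.
\end{Proposition}

\begin{proof}
Write $\rk J_1=n-r$, where $r\le a$. Since $J_1\subset\oM_1\cong M_1$,
\begin{equation}\label{eqn-tail}
\lambda_{r+1}+\dots+\lambda_n\le h_1\le\eta.
\end{equation}
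Take $\delta=1/a$. We claim that $E_{8a}=0$. Otherwise Proposition \ref{prop-curve} gives a second associated curve, of degree $a'<a$ and height $\eta'\le\frac1{4a}$. Its closure meets $V(x)$ in an integral curve $C''\ne C'$, which also contains the $e$ points $(t,f(t))$ with $t\in P$. Under a general linear projection to $C\times\PP^1$, the cycles $C'$ and $C''$ have images with no common component and with intersection number $(a\eta'+a'\eta)e<e$. This is a contradiction.

Hence $\sum E_j\le8aE_1$. By \eqref{eqn-tail}, at most $a$ of the $\lambda_i$ exceed $\delta$, and the terms with $l>a$ show that the double sum in \eqref{eqn-basic} is at least $(n-a)E_1-a\eta$. If $r<a$, then $E_1\ge1-\eta-r/a\ge1/a-\eta$, and \eqref{eqn-basic} gives
\[\kappa\le\frac na+a\eta-(n-9a)\left(\frac1a-\eta\right)\le9+n\eta\le13.\]
So $r=a$, which is the first assertion.

In particular $\pi_*\OO_{C'}(1)$ is generically globally generated, and its degree is non-negative. If $Z$ were singular at $p$, then $C'$ would have $e$ singular points. Applying (S2) to its normalization would give $\dg\pi_*\OO_{C'}(1)\le\eta-1<0$. So $Z$ has a smooth $\KK$-point and is geometrically integral. It has degree $a$ and spans a linear space of dimension at least $a$, so it is a rational normal curve.
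\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-assoc}(1)]
It remains to sharpen the bound on $\eta$. The ideal of a set of independent points is generated in degrees at most two. By (S1) for $J_1$ and $J_2$, every $J_j$ therefore has slopes at least $-2\eta$. The bundle $\oM_j/J_j$ has rank $a$ and $\dg=h_j-1$, and Lemma \ref{lem-det} gives $h_{j+1}\ge h_j+\eta$. This bundle embeds in the pushforward of $\OO(j)(-P')$ from the normalization of $C'$, where $P'$ consists of one point above each $(t,f(t))$, $t\in P$. By (S2) its slopes are at most $(j\eta-1)/a$. Put $E=1-h_1-a\delta$. Then \eqref{eqn-ex} gives
\begin{equation}\label{eqn-drop}
E_j\le1-h_j-a\delta\le E-(j-1)\eta\qquad\text{if }\ 2\eta\le\delta\le\frac{1-j\eta}a.
\end{equation}
By \eqref{eqn-tail}, the terms with $i\le a<l$ in \eqref{eqn-basic} add up to at least $(n-a)E-ah_1$. Rearranging \eqref{eqn-basic}, we find
\begin{equation}\label{eqn-sum}
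\sum_{j=1}^d(E-E_j)\le n\delta+(k+1+a)(1-a\delta)-\kappa.
\end{equation}

First take $\delta=2\eta$. The right side of \eqref{eqn-sum} is at most $\chi+a+9$, which is less than $0.39d$ by \eqref{eqn-Phi} and \eqref{eqn-first}. Inequality \eqref{eqn-drop} applies for $j\le q=\min(d,\lfloor1/\eta\rfloor-2a)$. Since the $E_j$ are non-increasing, the left side of \eqref{eqn-sum} is at least $\frac d2(q-1)\eta$. If $q<d$, this is at least $\frac d2(1-4a\eta)>0.42d$. So $q=d$, and we obtain
\[(d+2a)\eta\le1,\qquad\tfrac12d^2\eta\le\chi+a+10\le\Phi+a.\]
This finishes the proof if $a\le10/u$.

If $a>10/u$, then $n/a<k/10$. By \eqref{eqn-Phi} and \eqref{eqn-first} we have $\frac23uk<\kappa<k/5$, so $k<0.3d$. Now take $\delta=(1-d\eta)/a\ge2\eta$. Then \eqref{eqn-drop} applies for all $j\le d$, and \eqref{eqn-sum} gives
\[\left(\tfrac{d-1}2-k-1-a\right)d\eta\le\frac na<\frac k{10}.\]
The factor in parentheses exceeds $0.15d$. Hence $\frac12d^2\eta\le k/3\le\Phi$.
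\end{proof}

\subsection{The $d=2n$ case}
Here only lines occur, and we can keep track of all lower order terms.

\begin{proof}[Proof of Theorem \ref{thm-assoc}(2)]
We have $\kappa>\frac{n-1}2$, so $\lambda_1>\frac12$ by Proposition \ref{prop-basic}. The Harder-Narasimhan filtration of $M_1$ thus has a step $G$ of rank $n-1$. It defines an associated line $\ell$ of height $\eta=-\dg G=1-\lambda_1<\frac12$. The bundle $I\subset M_d$ of forms vanishing on $\ell$ is a quotient of $G\otimes A_{d-1}$, so its slopes are at least $-\eta$. Filtering $M_d/I=\pi_*\OO_Y(dH-\sigma)$ by powers of $x$ gives line bundles with $\dg=j\eta-1$, for $1\le j\le d$.

If $\eta\ge\frac13$, then $\ex_\eta M_d\le1-2\eta$. The quotient $N$ then gives $\kappa\le1+(n-3)\eta\le\frac{n-1}2$. So $\eta<\frac13$.

Let $T_0$ be the kernel of the surjection $T\to\Hom(G,M_1/G)$ from Proposition \ref{prop-setup}, and let $N_0=(M_d\oplus\OO_C^c)/T_0$. Then
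\[\rk N_0=2n-2,\qquad\dg N_0=\chi-(2n-2)+n\eta.\]
Let $q\le2n-2$ be the rank of the cokernel of $I\oplus\OO_C^c\to N_0$. The image of this map has $\dg\ge-(2n-2-q)\eta$. The cokernel is a quotient of $M_d/I$, so it has $\dg\ge\binom{q+1}2\eta-q$. Therefore
\begin{equation}\label{eqn-q}
\chi\ge(2n-2-q)(1-\eta)+\left(\tbinom{q+1}2-n\right)\eta.
\end{equation}
The right side is linear in $\eta$, and it is non-increasing in $q$ when $\eta\le\frac1{2n}$. It is at least $n-2$ for $\eta=\frac1{2n}$ and at least $n-\frac53$ for $\eta=\frac13$. Since $\chi<\frac{n-1}2\le n-2$, we conclude that $\eta<\frac1{2n}$. If $q\le2n-3$, then \eqref{eqn-q} gives $\chi\ge1+(2n^2-6n+2)\eta$.

It remains to exclude $q=2n-2$ when $\ell\cap D$ contains three distinct points $z_1,z_2,z_3$. In this case $T_0\to M_d/I$ has rank $2$. Near a general point of $C$ in $\yY$, move the pointed line $(\ell,p)$ to a fixed one $(\ell_0,p_0)$, by an element of $GL(n+1)$ that depends holomorphically on $(\ell,p)$. Restricting the equation to $\ell_0$ and rescaling gives a map $\theta$ to the affine space of binary forms with value $1$ at $p_0$. The group $\operatorname{Aut}(\ell_0,p_0)$ acts on this space, and the orbits in question have dimension $2$.

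On $T_0$, the differential $d\theta$ is identified with the map $T_0\to M_d/I$. It sends $\mathfrak{gl}(n+1)$ into the tangent space of the orbit. The stabilizer of $(\ell,p)$, which maps into $T_0$, already gives this whole tangent space. Now $T_0$ and $\mathfrak{gl}(n+1)$ span $\mathcal T$, so $\theta|_C$ is everywhere tangent to the orbits. Hence the cross ratio of $p,z_1,z_2,z_3$ is constant.

Represent the points by vectors, and let $[\ ,\ ]$ be a general skew form on $\CC^{n+1}$. Then $p$ is represented by $[z_3,z_2]z_1+\xi[z_1,z_3]z_2$ for a constant $\xi$. This expression is trilinear, so the height $e$ of $p$ is at most the sum of the heights of the $z_i$. That sum is at most $dH^2\cdot Y=2n\eta e<e$, a contradiction.
\end{proof}

\section{Sections of ruled surfaces}\label{sec-ruled}

We now show that an associated curve of small height forces $\chi$ to be large. The next theorem holds for every hypersurface $D$ of degree $d$ not containing $f(C)$.

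\begin{Theorem}\label{thm-ruled}
Let $Z$ be an associated rational normal curve of degree $a$ and height $\eta$, meeting $D$ in exactly $m\ge3$ geometric points. Put $w=(m-2)/a$. Then
\[\max(\chi,0)\ge w-(2dw-w^2+d+8)\eta.\]
If $a=1$, then $\max(\chi,0)\ge w-(2dw-w^2-2w+d-1)\eta$.
\end{Theorem}

We first consider an arbitrary smooth projective surface $\pi:X\to C$ with general fiber $\PP^1$ and a section $\sigma$. Put $K=K_{X/C}$. Let $R\subset X$ be a reduced curve of degree $m\ge3$ over $C$, containing neither $\sigma$ nor a vertical curve. Each singular fiber contains a $(-1)$-curve disjoint from $\sigma$. So $X$ is obtained from a $\PP^1$-bundle $X_0$ by some number $\nu$ of blowups away from $\sigma$, and $K^2=-\nu$.

\subsection{Local analysis}
Let $t\in C$, with local parameter $s$ and valuation $v$, and let $\nu_t$ be the number of blowups over $t$. The derivative along the fibers of a local equation of $R$ defines a section of $(K+R)|_R$, which is nonzero on each component. Let $\rho_t$ be the number of its zeros over $t$, counted with multiplicity on the normalization of $R$. Then $\sum\rho_t=(K+R)\cdot R$. If $(s,\zeta)$ are coordinates at a point of $X$, and the branches of $R$ through it have Puiseux expansions $\zeta_i$, then this point contributes $\sum_{i\ne j}v(\zeta_i-\zeta_j)$ to $\rho_t$.

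Choose a fiber coordinate $z$ on $X_0$ near $t$ with $\sigma=\{z=\infty\}$. Let $z_1,\dots,z_m$ be the Puiseux series giving the branches of $R$, and put
\[\tau_t=\min_{i\ne j}v(z_i-z_j).\]
Let $\Sigma$ be the set of $t$ with $\sigma(t)\in R$ or $\rho_t+\nu_t>0$. Put $\iota_t=1$ if $t\in\Sigma$ and $\sigma(t)\notin R$, and $\iota_t=0$ otherwise.

\begin{Lemma}\label{lem-local}
For every $t$ we have $(\sigma\cdot R)_t+\tau_t+\iota_t\le\rho_t+2\nu_t$.
\end{Lemma}

\begin{proof}
Suppose that $\sigma(t)\in R$. Let $z_1,\dots,z_l$ be the branches with a pole, put $\zeta_i=1/z_i$, and order them so that $v(\zeta_1)\ge\dots\ge v(\zeta_l)$. Then $(\sigma\cdot R)_t=\sum v(\zeta_i)$. If $l=1$, then $\tau_t\le v(z_1-z_2)=-v(\zeta_1)$ and we are done. If $l\ge2$, then $\tau_t\le v(\zeta_1-\zeta_2)-v(\zeta_1)-v(\zeta_2)$, so
\[(\sigma\cdot R)_t+\tau_t\le v(\zeta_1-\zeta_2)+\sum_{j=3}^lv(\zeta_j)\le\sum_{j=2}^lv(\zeta_1-\zeta_j)\le\rho_t.\]

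Suppose that $\sigma(t)\notin R$. After a translation, $\sum z_i=0$, and then $\tau_t=\min v(z_i)\ge0$. Let $l\ge0$ be the least integer such that the infinitely near point $s=z/s^l=0$ is not blown up in $X$. Then $l\le\nu_t$, and $(s,z/s^l)$ are coordinates on $X$ at that point. If $\tau_t\le l$, the claim follows from $\iota_t\le\rho_t+\nu_t$. If $\tau_t>l$, then all branches pass through the point, and $\tau_t-l\ge1/m$. Hence $\rho_t\ge m(m-1)(\tau_t-l)\ge\tau_t-l+1$.
\end{proof}

\subsection{Global analysis}
Let $B_m$ be the braid group and $\Delta^2\in B_m$ the full twist, which is central. We use the fractional Dehn twist coefficient, or twist number, $\omega:B_m\to\mathbb R$ of Malyutin \cite{Mal}; see also \cite[Proposition 2.1]{FH} and \cite{Fel}. It satisfies
\[|\omega(bb')-\omega(b)-\omega(b')|\le1,\qquad\omega(b^q)=q\,\omega(b)\ \ (q\in\mathbb Z),\qquad\omega(\Delta^2)=1,\]
and it vanishes on $B_{m-1}$. It follows that $\omega$ is invariant under conjugation and additive on commuting elements. In particular $\omega$ vanishes on every braid whose strands are divided into two nonempty groups by a fixed line in the plane. Indeed, such a braid is a product of two commuting braids, each conjugate into $B_{m-1}$.

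\begin{Proposition}\label{prop-MW}
We have
\[(K+R)\cdot(\sigma-R)-2\nu\le\max\bigl(2g(C)-2+|\sigma\cap R|,\,0\bigr).\]
\end{Proposition}

\begin{proof}
Fix a coordinate $z^*$ on the generic fiber with its pole at $\sigma$. Near $t$ we have $z^*=\alpha_tz+\beta_t$, with $\alpha_t$ and $\beta_t$ meromorphic on the base. The form $d(1/z^*)$ is a rational section of the conormal bundle of $\sigma$, so
\[-\sum_tv(\alpha_t)=-\sigma^2=K\cdot\sigma.\]
Outside a finite set containing $\Sigma$, the values of $z^*$ on $R$ form a family of $m$ distinct points of $\CC$. Let $b_t\in B_m$ be its monodromy around $t$. For $t\notin\Sigma$, we have $\tau_t=0$ and $b_t=\Delta^{2v(\alpha_t)}$.

We claim that $\omega(b_t)=\tau_t+v(\alpha_t)$ for all $t$. Call the right side $\tau$. Make a local base change $s=s_1^q$ after which all branches are single valued. This replaces $b_t$ by $b_t^q$. Up to a common translation, the points are now $s_1^{q\tau}y_i(s_1)$, where the $y_i$ are holomorphic and the $y_i(0)$ are not all equal. So $b_t^q$ is conjugate to $\Delta^{2q\tau}$ times the braid traced out by the $y_i$. For small $|s_1|$, a fixed line divides the $y_i$ into two nonempty groups. This proves the claim.

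Write $g=g(C)$. The relation in the fundamental group of the punctured curve says that the product of $g$ commutators and all the $b_t$ is trivial. Write each commutator as $(bb'b^{-1})\cdot b'^{-1}$, a product of two elements whose twist numbers cancel. Apart from central elements, on which $\omega$ is additive, the relation then has $2g+|\Sigma|$ factors. Moving the last factor to the other side and applying the defect inequality to the others gives
\[\Bigl|\sum_t\omega(b_t)\Bigr|\le\max(2g-2+|\Sigma|,0).\]
Since $|\Sigma|=|\sigma\cap R|+\sum\iota_t$, we obtain
\[K\cdot\sigma\le\max(2g-2+|\sigma\cap R|,0)+\sum_t(\tau_t+\iota_t).\]
Add $R\cdot\sigma$ to both sides and apply Lemma \ref{lem-local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ruled}]
Let $X$ be the minimal resolution of the normalization of $Y$, and let $R$ be the reduced horizontal part of the preimage of $D$. Then $|\sigma\cap R|\le|f^{-1}(D)|$. As $H$ is nef,
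\[H\cdot\sigma=e,\qquad H^2=\eta e,\qquad H\cdot R\le d\eta e.\]
Since $H$ is globally generated, $R^1\pi_*\OO_X(H)=0$. Since $Z$ is linearly normal, $\pi_*\OO_X(H)$ is generically globally generated. Its degree is $\frac12H\cdot(H-K)$ by Riemann-Roch, so $H\cdot K\le\eta e$.

Let $\eE_1,\dots,\eE_\nu$ be the total transforms of the exceptional curves, and let $\phi$ be the fiber class. Numerically and modulo $\phi$,
\[K\equiv-2\sigma+\sum\eE_i,\qquad H\equiv a\sigma-\sum c_i\eE_i.\]
The classes $\eE_i$ and $\phi-\eE_i$ are effective and vertical of $K$-degree $-1$, so each contains a $(-1)$-curve. By minimality, $H$ is positive on such curves. Hence $1\le c_i\le a-1$. Squaring $aK+2H$ gives
\[\sum c_i(a-c_i)=aH\cdot K+H^2\le(a+1)\eta e.\]
Thus $\nu\le3\eta e$ if $a\ge2$. If $a=1$, then $\nu=0$ and $H\cdot K=-\eta e$.

Put $w'=(m-1)/a\le w+1$. The classes $U=K+R-wH$ and $U'=\sigma-R+w'H$ have degree zero on the fibers, so $(U-U')^2\le0$. Also $U+U'\equiv\sum(1-c_i/a)\eE_i$ modulo $\phi$. Hence $4U\cdot U'\ge(U+U')^2\ge-\nu$. Now
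\[(K+R)\cdot(\sigma-R)=w(e-H\cdot R)-w'H\cdot U+U\cdot U',\]
and $H\cdot U\le(d+1-w)\eta e$, where $w<d$. Proposition \ref{prop-MW} gives
\[\max(\chi,0)\ge w-dw\eta-(w+1)(d+1-w)\eta-7\eta,\]
which is the first inequality. If $a=1$, then $w'=w+1$, the last term is absent, and $d+1-w$ may be replaced by $d-1-w$. This gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Suppose that $f(C)\not\subset D\cup S$ and $\chi<\Phi-200$. Then $k\ge\Phi>199$, and $e>n$ by the definition of $S$. Let $Z$ be given by Theorem \ref{thm-assoc}(1). For general $t$, the fiber $Y_t$ is a smooth rational curve of degree $a\le n$ through the point $f(t)\notin D\cup S$. By the definition of $S$, we have $w=(m-2)/a\ge k$, and in particular $m\ge3$.

By \eqref{eqn-Phi} and the bound on $\eta$, we have $2(d-k)\eta\le\frac12+\frac{40}k<1$ and $(d+8)\eta\le1$. So the first bound of Theorem \ref{thm-ruled} is increasing in $w$ for $w\ge k$, and
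\[\max(\chi,0)\ge k-(2u-u^2)d^2\eta-1\ge k-(4u-2u^2)\left(\Phi+\frac{10}u\right)-1\ge\Phi-41.\]
This contradiction proves \eqref{eqn-main}.

Now let $d=2n$ with $n\ge3$, and suppose that $f(C)$ lies neither in $D$ nor in the closure of the union of the lines meeting $D$ in at most $n$ points. We may assume that $\chi<\frac{n-1}2$. The line given by Theorem \ref{thm-assoc}(2) has $m\ge n+1$, so $w\ge n-1$. Since $\eta<\frac1{2n}$, the second bound of Theorem \ref{thm-ruled} is increasing in $w$ in this range. The two theorems give
\[\chi\ge1+(2n^2-6n+2)\eta,\qquad\chi\ge n-1-(3n^2-2n)\eta.\]
Three times the first inequality plus twice the second reads $5\chi\ge2n+1-(14n-6)\eta$. This proves \eqref{eqn-2n} if $(14n-6)\eta\le3$. Otherwise the first inequality alone gives $\chi\ge\frac{n(3n-2)}{7n-3}\ge\frac25(n-1)$.
\end{proof}

The upper bound quoted in the introduction comes from a standard family of lines.

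\begin{Proposition}\label{prop-sharp}
Let $D\subset\PP^n$ be a hypersurface of degree $d\ge n+2$. Every point of $\PP^n\setminus D$ lies on a line with $\chi\le d-n-1$. Hence no proper closed subset $S$ allows $\epsilon>d-n-1$.
\end{Proposition}

\begin{proof}
Let $D=V(F)$ and $q\notin D$. The $n$ forms $F,\partial_qF,\dots,\partial_q^{n-1}F$ have a common zero $z\ne q$. The line through $q$ and $z$ has contact of order at least $n$ with $D$ at $z$, so it meets $D$ in at most $d-n+1$ points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cyclic}]
Let $\widehat C$ be a curve of genus $\widehat g$ and degree $\widehat e$ on the cover, whose image in $\PP^n$ is not contained in $D\cup S$. Let $i$ be the number of its points over $D$. The pullback of $D$ to $\widehat C$ has degree $2n\widehat e$, and all its multiplicities are divisible by $2n$. So $i\le\widehat e$. The Riemann-Hurwitz formula and \eqref{eqn-2n}, applied to the normalization of the image, give $2\widehat g-2+i\ge\frac25(n-1)\widehat e$. Therefore $2\widehat g-2\ge\frac15(2n-7)\widehat e$.
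\end{proof}

\end{document}
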